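\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\title[Soficity and hyperbolization]{Soficity and the hyperbolization of Benjamini--Schramm limits of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
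We prove that a discrete torsion-free invariant random subgroup of $\mathrm{PSL}_2(\C)$ is a Benjamini--Schramm limit of closed hyperbolic 3-manifolds if and only if it is sofic. The method is to solve the flatness equations on most of a finite triangulation, and then to recover the geometry from geometrization by a volume comparison. In particular, every such subgroup which is almost surely finitely generated is a limit of lattices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that $M$ is an oriented hyperbolic 3-manifold of finite volume. A random frame of $M$ determines a random lattice in $G=\mathrm{PSL}_2(\C)$ whose law is invariant under conjugation. In general, a conjugation-invariant probability measure on the Chabauty space of closed subgroups is called an \emph{invariant random subgroup} (IRS). It is \emph{co-sofic} if it lies in the closed convex hull of the IRSs given by lattices. Ab\'ert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet \cite[Question 5]{7s} asked whether every ergodic IRS of a simple Lie group, other than the group itself, is a limit of lattices; see also \cite[Section 6]{G18}. This is the continuous form of the Aldous--Lyons problem \cite{AL}, and the answer is positive in higher rank. Gelander \cite{G26} recently gave counterexamples in rank one, using coverings with non-sofic deck group. This leaves the problem of deciding which IRSs are limits of lattices. In this paper we solve it for hyperbolic 3-manifolds. Throughout, manifolds are oriented and need not be connected.

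\begin{theo}\label{thm:main}
Let $\mu$ be an IRS of $\mathrm{PSL}_2(\C)$ which is almost surely discrete and torsion-free. The following are equivalent:
\begin{enumerate}[(i)]
\item $\mu$ is sofic;
\item $\mu$ is a Benjamini--Schramm limit of complete Riemannian 3-manifolds of finite volume;
\item $\mu$ is co-sofic;
\item $\mu$ is a Benjamini--Schramm limit of closed hyperbolic 3-manifolds.
\end{enumerate}
If $\mu$ is ergodic, the manifolds in (iv) can be taken connected.
\end{theo}

Condition (i) only concerns approximation by finite graphs, while (iv) asks for rigid geometric objects. Thus hyperbolic geometry in dimension three adds no obstruction to the combinatorial one.

We now explain the terms. We identify $\mu$ with the law of the pointed manifold $\Gamma\backslash\HH$; these are the unimodular random hyperbolic manifolds of Ab\'ert and Biringer \cite{AB}. Manifolds $N_k$ of finite volume, possibly with boundary, \emph{Benjamini--Schramm converge} (BS-converge) to $\mu$ if $(N_k,x_k)$, with $x_k$ uniformly distributed, converges in law to $\mu$ for the pointed smooth topology.

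Let $G$ act on a standard probability space $\Omega$, preserving the measure, with discrete torsion-free stabilizers. The images of the orbits in $\Omega/\mathrm{SO}(3)$ are complete hyperbolic 3-manifolds, called \emph{leaves}. A \emph{cross section} is a Borel set $Y\subset\Omega/\mathrm{SO}(3)$ which meets almost every leaf in a nonempty locally finite set and has finite \emph{intensity}, i.e.\ a finite expected number of points per unit volume. Lying on the same leaf is an equivalence relation on $Y$ which preserves the normalized transverse measure.

\begin{defi}
Following Elek and Lippner \cite{EL}, a probability measure preserving countable Borel equivalence relation is \emph{sofic} if every Borel graph of bounded degree contained in it, with Borel marks in a compact metric space, is a local weak limit of finite marked graphs. An IRS is \emph{sofic} if it is the law of the stabilizers of an action as above which has a cross section with sofic relation.
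\end{defi}

The criterion is easy to check in the following cases.

\begin{cor}\label{cor:fg}
A discrete torsion-free IRS of $G$ is co-sofic if it is almost surely finitely generated. The same holds if it comes from an action with a hyperfinite or treeable cross section.
\end{cor}

\begin{cor}\label{cor:normal}
Let $\Gamma<G$ be a torsion-free cocompact lattice and let $K$ be a normal subgroup of $\Gamma$. The IRS of $G$ induced from $K$ is co-sofic if and only if the group $\Gamma/K$ is sofic.
\end{cor}

The doubly degenerate examples of \cite{7s} were constructed as limits of mapping tori. Corollary~\ref{cor:fg} applies to all doubly degenerate IRSs, including those with cusps or with arbitrarily short geodesics. In Corollary~\ref{cor:normal} the necessity is due to Gelander \cite{G26}, and we prove the converse.

For a compact 3-manifold $W$ whose boundary is a possibly empty union of tori, let $M(W)$ be the disjoint union of the hyperbolic pieces in the geometric decompositions of its prime summands, with their complete metrics. The proof of Theorem~\ref{thm:main} passes through the following notion.

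\begin{defi}\label{def:almost}
Let $W_k$ be compact triangulated 3-manifolds bounded by tori. Let $N_k\subset W_k$ be a subcomplex which is a 3-manifold, with a hyperbolic metric of volume $V_k$ in which its tetrahedra are geodesic of diameter at most $3$. No convexity of $\partial N_k$ is assumed. We call $(W_k,N_k)$ an \emph{almost hyperbolic approximation} of $\mu$ if:
\begin{enumerate}[({A}1)]
\item the flat $G$-bundle of $N_k$ extends over $W_k$;
\item $\area(N_k\cap\partial W_k)=o(V_k)$;
\item there are $R_k\to\infty$ and a collar $\U_k\subset N_k$ of some components of $\partial W_k$ such that all but $o(V_k)$ tetrahedra of $W_k$ lie in $N_k$ and consist of points whose closed $R_k$-ball in $N_k$ either misses $\partial N_k$ or lies in $\U_k$;
\item $N_k$ BS-converges to $\mu$.
\end{enumerate}
\end{defi}

\begin{theo}\label{thm:exist}
Every sofic IRS of $G$ has an almost hyperbolic approximation.
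\end{theo}

\begin{theo}\label{thm:hyp}
If $(W_k,N_k)$ is an almost hyperbolic approximation of $\mu$, then $\vol M(W_k)/V_k\to1$ and $M(W_k)$ BS-converges to $\mu$.
\end{theo}

The argument has three steps. In the first, we triangulate the leaves. Soficity gives finite complexes with $G$-connections that are nearly flat, and we make them exactly flat on most triangles. The flatness equations are redundant. We remove the redundancy with a one-ended spanning forest and a trace identity on the boundary tori, and we solve what remains by $L^2$-vanishing and restricted invertibility. In the second step, we close up the resulting incomplete manifold with few tetrahedra, in such a way that its holonomy extends. This gives a lower bound for the volume of the hyperbolic pieces. In the third step, a barycenter map to these pieces gives the matching upper bound. The map is therefore nearly isometric and nearly bijective.

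\begin{rem}
Approximation of Lie groups by incomplete local models was introduced by Bowen and Burton \cite{BB}. For surface groups, Lazarovich, Levit and Minsky \cite{LLM} showed how to repair approximate coverings. The barycenter method is due to Besson, Courtois and Gallot \cite{BCG}; its almost extremal case is studied there and in \cite{FS,Song}, for a fixed hyperbolic manifold. Lemma~\ref{lem:vol} is a version of the volume inequality for representations \cite{BBI}, and Lemma~\ref{lem:fill} adapts the doubling trick behind mitotic groups \cite{BDH}. In Lemma~\ref{lem:newton} we extend a system of equations beyond its natural domain, solve the extended system, and then locate the solution. This device is used for curvature equations on triangulated 3-manifolds in \cite{LY,FGH}. We do not treat IRSs with torsion, or dimensions other than three.
\end{rem}

Section~\ref{sec:pre} collects known results. Section~\ref{sec:flat} constructs the flat connections and closes up the boundary, and Section~\ref{sec:bar} contains the two volume estimates. The theorems and corollaries above are proved in Section~\ref{sec:proof}.

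\section{Preliminaries}\label{sec:pre}

\subsection{Sofic equivalence relations}

Soficity does not depend on the cross section. Indeed, given a second cross section $Y'$, send each of its points to a nearest point of $Y$ and number the fibers, which are finite by the mass transport principle. Outside a set of arbitrarily small measure, a marked graph on $Y'$ is then encoded by a marked graph of bounded degree on $Y$. Also, a relation which splits into two invariant parts is sofic if and only if both parts are.

\begin{prop}\label{prop:graphs}
\begin{enumerate}[(i)]
\item Hyperfinite relations, treeable relations, and orbit relations of Bernoulli shifts of sofic groups are sofic \cite{EL}.
\item A locally finite measure preserving Borel graph whose components are finite or two-ended is hyperfinite almost everywhere \cite{JKL}.
\item A locally finite probability measure preserving Borel graph whose components are infinite and not two-ended has, almost everywhere, a Borel spanning forest all of whose trees are one-ended \cite{CGMT}.
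\end{enumerate}
\end{prop}

The next lemma is the usual Poisson sampling argument; compare \cite{AB}.

\begin{lem}\label{lem:easy}
In Theorem~\ref{thm:main}, each of (ii) and (iii) implies (i).
\end{lem}

\begin{proof}
Let $N_k$ be manifolds or hyperbolic orbifolds of finite volume converging to $\mu$. In the orbifold case, the distance from a random point to the singular set tends to infinity in probability, since $\mu$ is torsion-free. Put on $N_k$, and on the limit, a Poisson process of intensity one with independent uniform marks in $[0,1]$. The Palm measures converge weakly. Those of the $N_k$ are mixtures of finite configurations with a uniform root.

In the limit, the distances from a point of the configuration to the other points are almost surely distinct. So the $j$-th nearest neighbor depends continuously on the configuration almost everywhere. A marked Borel graph is described by a Borel function listing the marks at the root and the ranks of its neighbors. Approximate this function in probability by one with finitely many values which is continuous almost everywhere. Evaluate the latter on many independent samples from $N_k$ and delete inconsistent edges. This gives the required finite graphs, so the relation of changing the root is sofic.

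On a manifold of infinite volume the marked configuration has no symmetry. Hence the action of $G$ on framed manifolds with configurations has the correct stabilizers, and the part of $\mu$ of infinite covolume is sofic. The remaining part is realized by actions with orbits $\Gamma\backslash G$ of finite volume, whose cross sections have finite classes.
\end{proof}

\subsection{Volume estimates}

Let $v_3$ be the maximal volume of a geodesic tetrahedron in $\HH$. The following combines geometrization \cite{KL}, the computation of simplicial volume \cite{Gr,Th,So}, and Gromov's equivalence theorem \cite{Gr,BBF}.

\begin{prop}\label{prop:simpl}
Let $W$ be a compact 3-manifold bounded by tori. For every $\epsilon>0$ there is a real relative fundamental cycle $z$ with $v_3\|z\|_1\le\vol M(W)+\epsilon$ and $\|\partial z\|_1\le\epsilon$.
\end{prop}

\begin{prop}[Appendix B in \cite{BCG}]\label{prop:bcg}
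Let $H$ be a positive semidefinite symmetric $3\times3$ matrix with $\tr H=1$ and $\|H\|<1$. Then
\[
\frac{(\det H)^{1/2}}{\det(I-H)}\le\Big(\frac{\sqrt3}{2}\Big)^3 .
\]
If the left side tends to the right side along a sequence, then $H\to I/3$.
\end{prop}

\subsection{Linear estimates}

On a complete hyperbolic 3-manifold, let $E$ be the flat bundle with fiber $\mathfrak{sl}_2(\C)$, with its canonical metric. We identify $E$ with its dual by $\mathrm{Re}\tr$.

\begin{prop}[\cite{MM}, see also \cite{MP}]\label{prop:gap}
In every degree, the Hodge Laplacian $\Delta$ on $E$-valued $L^2$ forms is bounded below by a positive constant.
\end{prop}

We also need the restricted invertibility theorem of Bourgain and Tzafriri, in the form proved by Spielman and Srivastava. We state it for projections.

\begin{prop}[\cite{SS}]\label{prop:ss}
Let $\Pi$ be an orthogonal projection of $\R^m$ of rank $p\geq1$, and let $0<t<1$. There is a set $J$ of at least $\lfloor t^2p\rfloor$ indices such that $|\Pi u|^2\ge(1-t)^2\frac pm|u|^2$ for all $u$ supported on $J$.
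\end{prop}

\section{Flat connections on finite triangulations}\label{sec:flat}

Fix an action of $G$ with a sofic cross section, and a number $D\ge10$. We use the thick-thin decomposition of the leaves for a fixed constant smaller than the Margulis constant. The \emph{depth} of a point is its distance to the thick part. The injectivity radius at a point is bounded below in terms of its depth.

\begin{lem}\label{lem:tri}
In almost every leaf $M$ one can choose, in a Borel way, a connected submanifold $Z$ bounded by tori, a geodesic simplicial triangulation of $Z$, and a subcomplex $\U$ which is a collar of $\partial Z$, such that:
\begin{enumerate}[(i)]
\item the tetrahedra have diameter at most $2$ and finite intensity, and the number of them meeting any unit ball of $M$ is bounded in terms of $D$;
\item $Z$ contains all points of depth less than $D$, and each component of $M-Z$ is a convex neighborhood of a closed geodesic or of a rank two cusp;
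\item $\U$ contains all points of $Z$ at distance less than $D-1$ from $\partial Z$;
\item the expected area of $\partial Z$ per unit volume tends to $0$ as $D\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a thin component $U$ \emph{deep} if it is a rank two cusp or a tube of radius at least $D+2$. Let $U^t$ be the set of points of $\overline U$ of depth at least $t$. For deep $U$ and $t\in\{0,D\}$, choose a maximal $\frac12$-separated subset of $\partial U^t$. Let $C_U^t$ be the quotient of the closed convex hull of its preimage in a lift of $\overline U$. Every half-space meeting the lift of $U^{t+1}$ contains a point of this preimage, so $U^{t+1}\subset C^t_U\subset U^t$. Geodesic segments in the shell between these two sets have bounded length. Hence $\partial C_U^t$ is a polyhedral torus whose local complexity is bounded in terms of $D$. Put
\[
Z=M-\bigcup_U\operatorname{int}C_U^D,\qquad \U=\bigcup_U\big(C^0_U-\operatorname{int}C^D_U\big).
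\]
Then (ii) and (iii) hold. By convexity, $\area\partial C^D_U\le\area\partial U^D\le\vol(U^{D-1}-U^D)$. The probability that a point has depth at least $D-1$ tends to zero, which gives (iv).

Choose a maximal $1$-separated subset of $M$, and consider the Voronoi cells of its preimage in $\HH$. They have diameter at most $2$, and the cells touching a given one have their centers in boundedly many orbits. Consider a cell whose projection meets $Z$. If its center has depth at most $D+3$, each orbit contributes boundedly many neighbors, by the bound on the injectivity radius. Otherwise the center lies in a rank one cusp, with group generated by $z\mapsto z+1$. There the cell centered at $q$ lies in the slab $|\mathrm{Re}\,z-\mathrm{Re}\,q|\le\frac12$, so each orbit contributes at most three neighbors.

The centers of depth at most $D+3$ have finite intensity. Now take a center $q$ of depth in $[j,j+1]$ in a rank one cusp, at Euclidean height $h$. Assign to it the set of points of this cusp with depth at most $1$ and $|\mathrm{Im}\,z-\mathrm{Im}\,q|\le h$. These sets have volume at least $ce^j$, and for fixed $j$ they have bounded overlap. By mass transport such centers have intensity $O(e^{-j})$. Thus the cells meeting $Z$ have finite intensity.

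Cut each of these cells along the planes of those faces of the $C_U^t$ which meet it, and keep the convex pieces lying over $Z$. Overlay the subdivisions induced on common faces, cone off edges, faces and pieces from their barycenters, and subdivide barycentrically twice. The result descends to a triangulation satisfying (i).
\end{proof}

A \emph{connection} on a simplicial complex assigns elements $g_{uv}=g_{vu}^{-1}\in G$ to the oriented edges. The holonomy of a triangle $f=uvw$ with base vertex $u$ is $\hol_f=g_{uv}g_{vw}g_{wu}$, and $f$ is \emph{flat} if $\hol_f=1$. A Borel choice of frames at the vertices gives a connection on $Z$, with values in a compact set, for which all triangles are flat. It determines the geometry of $Z$.

\begin{prop}\label{prop:flat}
The complex $Z$, marked with $\U$ and with its connection, is a local weak limit of finite marked simplicial complexes of bounded degree in which the proportion of non-flat triangles tends to zero.
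\end{prop}

Soficity by itself only gives holonomies close to $1$. To correct them we use the following lemma. A map $\Phi=(\Phi_1,\dots,\Phi_m)$ on $[-1/d,1/d]^n$ is \emph{$d$-sparse} if each $\Phi_i$ involves at most $d$ variables, each variable occurs in at most $d$ of the $\Phi_i$, and all first and second partial derivatives are bounded by $d$.

\begin{lem}\label{lem:newton}
Given $d$, $s>0$ and $0<\theta<\frac14$, there is $\epsilon>0$ with the following property. Let $\Phi$ be $d$-sparse with $\|\Phi(0)\|_\infty\le\epsilon$, and let $A$ be its derivative at $0$. If at most $\theta m$ eigenvalues of $AA^T$ are smaller than $s^2$, then there is a point $x$ with $\|x\|_\infty\le\theta$ at which all but at most $4\theta m+1$ of the $\Phi_i$ vanish.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:ss}, with $t=1-\theta$, to the spectral projection $\Pi$ of $AA^T$ for $[s^2,\infty)$. We obtain a set $J$ of at least $(1-3\theta)m-1$ indices such that
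\[
|A^Tu|\ge s|\Pi u|\ge c|u|,\qquad c=s\theta\sqrt{1-\theta},
\]
for $u$ supported on $J$. So the rows of $A$ indexed by $J$ have a right inverse $B$ with $\|B\|\le1/c$.

Write $\Phi(x)=\Phi(0)+Ax+Q(x)$. On the cube $[-r,r]^n$ the derivative of $Q$ has operator norm at most $d^3r$. Fix $r\le\min(\theta,1/d)$ with $d^3r\le c/2$, and let $\chi$ be the nearest point projection onto this cube. The map
\[
x\longmapsto -B\big(\Phi(0)+Q(\chi x)\big)_J
\]
is a $\frac12$-contraction of Euclidean $\R^n$. Its fixed point satisfies $|x|\le2\epsilon\sqrt m/c$, so at most $4\epsilon^2m/(cr)^2$ of its coordinates are changed by $\chi$. For small $\epsilon$, these coordinates occur in at most $\theta m$ equations. Every other $\Phi_i$ with $i\in J$ vanishes at $\chi x$.
\end{proof}

Next we select the equations. Assume for now that the dual graph of $Z$ is almost surely infinite and not two-ended, and choose in it a one-ended spanning forest by Proposition~\ref{prop:graphs}. Each tetrahedron has one outgoing face and finitely many descendants. Let $\E$ be the set of triangles not crossed by the forest; it contains those of $\partial Z$. If three faces of a tetrahedron are flat, so is the fourth. By induction:
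\begin{equation}\label{eq:forest}
\parbox{0.82\textwidth}{the outgoing face of a tetrahedron is flat, provided that all faces in $\E$ of this tetrahedron and of its descendants are flat.}
\end{equation}

There is one more redundancy on each torus $T\subset\partial Z$. Choose a \emph{distinguished} triangle $f\subset T$, and edge loops in $T$ at its base vertex whose commutator is $\partial f$ in $\pi_1(T-\operatorname{int}f)$. Let $a,b\in\mathrm{SL}_2(\C)$ be lifts of their holonomies. We may assume that $b\ne\pm I$, and we choose a nilpotent $n_f\in\mathfrak{sl}_2(\C)$ of unit norm with $\tr(n_fb)\ne0$. Consider a nearby connection on $T$ which is flat on the other triangles. Then $\hol_f=aba^{-1}b^{-1}$, so $\tr((\hol_f-I)b)=0$. Since $\exp(tn_f)=I+tn_f$, such a connection satisfies
\begin{equation}\label{eq:torus}
\log\hol_f\in\C n_f\quad\Longrightarrow\quad\hol_f=1 .
\end{equation}

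For $\theta>0$, let $\E_\theta\subset\E$ consist of the triangles on which the injectivity radius exceeds a positive constant, chosen so that $\E_\theta$ omits a proportion less than $\theta$ of $\E$.

\begin{lem}\label{lem:vanish}
Almost surely the following holds. Let $z=(z_f)$ be a square-summable simplicial 2-cycle with coefficients in $E$, supported on $\E_\theta$. If $\tr(z_fn_f)=0$ for every distinguished triangle $f$, then $z=0$.
\end{lem}

\begin{proof}
The lifts of the triangles of $\E_\theta$ have bounded diameter, and each unit ball of $\HH$ meets boundedly many of them. By the trace inequality, integration over $z$ is a bounded functional on $E$-valued 2-forms of class $W^{1,2}$ on the leaf $M$.

For a smooth compactly supported 3-form $\varphi$, put $\beta_\varphi=d^*\Delta^{-1}\varphi$. Then $d\beta_\varphi=\varphi$ and $d^*\beta_\varphi=0$. By Proposition~\ref{prop:gap} and the Weitzenb\"ock formula, $\|\beta_\varphi\|_{W^{1,2}}\le C\|\varphi\|_{L^2}$. So there is an $L^2$ section $w$ of $E$ with $\langle w,\varphi\rangle=z(\beta_\varphi)$. If $\psi$ is a smooth compactly supported 2-form, then $\psi-\beta_{d\psi}$ is closed. By Proposition~\ref{prop:gap} it equals $d\eta$ for a smooth $\eta\in W^{1,2}$. Cutting off $\eta$, we see that it is a $W^{1,2}$-limit of differentials of compactly supported forms, so $z$ vanishes on it. Hence $z(\psi)=\langle w,d\psi\rangle$. This means that $w$ is parallel off the support of $z$, and that $z_f$ is its jump across $f$.

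In particular $w$ is parallel along each tree of the forest. The square-integrable parallel sections over the tetrahedra of a tree form a finite-dimensional space. If this space is nonzero, the squared norms of an orthonormal basis define a canonical probability measure on the tree. Let each tetrahedron of the tree send out unit mass according to this measure. As the tree is infinite, some tetrahedron receives infinite mass. By mass transport this has probability zero. Thus $w=0$ on $Z$.

On the component of $M-Z$ bounded by $T$, the section $w$ commutes with $b$. So it is a multiple of $b-b^{-1}$, and it equals $\pm z_f$ at the distinguished triangle. Since $\tr((b-b^{-1})n_f)=2\tr(bn_f)\ne0$, the multiple is zero. Hence $w=0$ and $z=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
We may treat invariant parts of the action separately. Where the dual graph is finite or two-ended, the relation is hyperfinite. After deleting an arbitrarily small proportion of the simplices, $Z$ splits into finite subcomplexes. Disjoint unions of independent samples of these give approximations that are flat everywhere.

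On the remaining part, fix $\theta$. Take finite complexes converging to $Z$, where the marks also record the forest, $\E_\theta$, the base vertices, the distinguished triangles and the $n_f$. Orient the edges, and replace $g_e$ by $\exp(x_e)g_e$ with unknowns $x_e\in\mathfrak{sl}_2(\C)$. For $f\in\E_\theta$ impose the real equations expressing
\[
\log\hol_f\in\C n_f\ \text{ if $f$ is distinguished},\qquad\log\hol_f=0\ \text{ otherwise}.
\]
After a vanishing proportion of the equations is dropped, this is a $d$-sparse system $\Phi$, with $d$ fixed and $\|\Phi(0)\|_\infty\to0$.

The entries of $AA^T$ are bounded continuous local functions of the marks. By convergence of moments, its eigenvalue distribution tends to the expected spectral measure of the corresponding operator on $Z$. On $Z$, the derivative of $\log\hol$ is the coboundary with coefficients in $E$. So the $\ell^2$-kernel of $A^T$ consists of cycles as in Lemma~\ref{lem:vanish}, and it is zero. The limiting measure therefore has no atom at $0$, and it gives mass less than $\theta$ to some interval $[0,s^2]$. Lemma~\ref{lem:newton} applies far out in the sequence.

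Now let $\theta\to0$ along a diagonal sequence. The corrected complexes still converge to $Z$, and the equation attached to a random triangle of $\E$ holds with probability tending to one. The tori and the sets of descendants in $Z$ are finite. So \eqref{eq:torus} and \eqref{eq:forest} show that a random triangle is flat with probability tending to one.
\end{proof}

Removing the non-flat part creates boundary. Doubling along it would mix $\mu$ with its mirror image, so we close it up in a different way. Below, $C$ denotes constants depending only on $d$, and triangulations may be subdivided barycentrically a bounded number of times.

\begin{lem}\label{lem:fill}
Let $S$ be a closed surface with a triangulation having $t$ triangles and vertex degrees at most $d$. For some $m\ge1$, the union of $m$ copies of $S$ and some tori is the oriented boundary of a triangulated 3-manifold with at most $Cmt$ tetrahedra.
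\end{lem}

\begin{proof}
The barycentric subdivision presents $S$ as a branched cover of the sphere, of degree $3t$, with three branch values and bounded local degrees. Replace a disc around each branch value by a one-holed torus, obtaining a fixed closed surface $\Sigma$. A product of two disjoint $j$-cycles is a commutator in the symmetric group on $2j$ letters. So the one-holed torus has a $2j$-sheeted cover bounded by two $j$-fold circles. In two copies of $S$, replace each pair of corresponding discs of local degree $j$ by this cover. We obtain an unbranched cover $S'\to\Sigma$ of degree $6t$. Each replacement is realized by attaching a 3-manifold of bounded size. Thus two copies of $S$ are cobordant to $S'$ using $Ct$ tetrahedra.

In $H_2(\Sigma\times\Sigma)$, the class $[\Sigma\times\mathrm{pt}]+[\mathrm{pt}\times\Sigma]-[\text{diagonal}]$ is a sum of classes of tori. In degree two, homology equals oriented bordism. So we can fix a compact triangulated 3-manifold mapping to $\Sigma\times\Sigma$, bounded by these three copies of $\Sigma$ and some tori. Let $\hat S\to\Sigma$ be a finite regular cover, of degree $q$, which covers every component of $S'$. Pull back the cover $S'\times\hat S\to\Sigma\times\Sigma$ to the 3-manifold. The result has at most $Cqt$ tetrahedra. Over $\mathrm{pt}\times\Sigma$ and over the diagonal, its boundary consists of $6t$ copies of $\hat S$, with opposite orientations. Glue these together. What remains of the boundary is $q$ copies of $S'$ and some tori, so we take $m=2q$.
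\end{proof}

\begin{lem}\label{lem:close}
Let $N$ be a compact triangulated 3-manifold with a flat $G$-bundle. Suppose that $\partial N$ consists of a surface $S$ as in Lemma~\ref{lem:fill} and a union $T$ of tori. For some $m\ge1$ there is a compact triangulated 3-manifold $W$ bounded by tori, made of $m$ disjoint positively oriented copies of $N$ and at most $Cmt$ other tetrahedra, over which the flat bundle extends. The copies of $N$ meet $\partial W$ exactly in the copies of $T$.
\end{lem}

\begin{proof}
Replace $N$ by the number of copies given by Lemma~\ref{lem:fill}. Attach $S\times[-1,1]$ along $S\times\{-1\}$, and attach the filling along $S\times\{1\}$. Remove an open regular neighborhood of the trivalent graph in $S\times\{0\}$ dual to the triangulation, and call the result $W'$. We choose the neighborhood and its triangulation symmetric under the reflection $\sigma$ of $S\times[-1,1]$. The new boundary consists of a pair of pants for each triangle of $S$ and an annulus for each edge.

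The surface $S\times\{0\}$ meets $W'$ in discs, one for each vertex $v$ of $S$. Use the given flat bundle below these discs and the trivial bundle above them, and glue over the disc at $v$ by a constant isomorphism $h_v$. For a triangle $uvw$, trivialize the given bundle over it. The holonomy group of the corresponding pair of pants is generated by $a=h_u^{-1}h_v$ and $b=h_w^{-1}h_v$, and $\sigma$ inverts both generating loops. For generic $(h_v)$, all these pairs $(a,b)$ are irreducible. Then $ab-ba$ is invertible and conjugates $(a,b)$ to $(a^{-1},b^{-1})$. So on each pair of pants, $\sigma$ lifts to an automorphism of the flat bundle.

Take two copies of $W'$ with the same orientation, and glue corresponding pairs of pants by $\sigma$. Since $\sigma$ reverses their orientation, the result $W$ is oriented compatibly with both copies. The bundles glue, and the annuli close up to tori.
\end{proof}

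\section{Volumes and barycenter maps}\label{sec:bar}

In this section $W$ is a compact triangulated 3-manifold bounded by tori. In the proofs we may assume that $W$ is connected. We write $\wt W$ for the universal cover.

\begin{lem}\label{lem:vol}
Suppose that $W$ carries a flat $G$-bundle. Choose a point over each vertex in the associated $\HH$-bundle, and use these points to straighten the simplices. Let $\mathcal V$ be the total signed volume of the straightened tetrahedra, and $\mathcal A$ the total area of the straightened triangles of $\partial W$. Then $\mathcal V\le\vol M(W)+\frac12\mathcal A$.
\end{lem}

\begin{proof}
Let $\rho$ be the holonomy, and extend the choice to a $\rho$-equivariant map $q:\wt W\to\HH$. For a singular 3-simplex with lifted vertices $x_0,\dots,x_3$, let $c=\vol(qx_0,\dots,qx_3)$. This is a cocycle bounded by $v_3$. For each boundary torus fix a component of its preimage in $\wt W$, an invariant mean on the abelian stabilizer of this component, and a point $p\in\HH$. For a triangle with vertices $x_0,x_1,x_2$ in this component, let $b$ be the mean of $\gamma\mapsto\vol(\rho(\gamma)p,qx_0,qx_1,qx_2)$. Then $b$ is a cochain on $\partial W$, bounded by $v_3$, with $\delta b=c$. So $c(z)-b(\partial z)$ is the same for all relative fundamental cycles $z$, and it is at most $\vol M(W)$ by Proposition~\ref{prop:simpl}. A geodesic cone in $\HH$ has volume at most half the area of its base. So for the cycle of the triangulation, this number is at least $\mathcal V-\frac12\mathcal A$.
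\end{proof}

We measure the distance between probability measures by $\|\sqrt\nu-\sqrt{\nu'}\|_{L^2}$. This distance does not increase under push-forward. A family $(\nu_x)_{x\in\wt W}$ of probability measures on $\wt W$ is \emph{admissible} if it is equivariant and Lipschitz on each simplex, the support of $\nu_x$ is within bounded distance of $x$, and for $x\in\partial\wt W$ this support lies in the boundary component containing $x$.

\begin{prop}\label{prop:bar}
Let $\nu$ be admissible, and let $\U$ be a collar of some components of $\partial W$. There are an open set $\OO\subset W$, a locally Lipschitz map $F:\OO\to M(W)$, and a field $H$ along $F$ of matrices as in Proposition~\ref{prop:bcg}, such that:
\begin{enumerate}[(i)]
\item almost every point of $M(W)$ has a preimage at which $\Jac F>0$;
\item if $\nu_x$ is supported in one component of the preimage of $\U$, then $x$ does not lie over $\OO$;
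\item where $\nu$ is $L$-Lipschitz for a Riemannian metric on the source, we have $(I-H)\,dF=H^{1/2}B$ with $\|B\|\le2L$, and hence $|\Jac F|\le(\sqrt3L)^3$;
\item there are absolute constants $r_0,C_0>0$ as follows: if a unit speed path of length at most $r_0$ starts at a point of $\OO$ with $\|H\|\le\frac25$, and $\nu$ is $1$-Lipschitz along it, then it stays in $\OO$ and $F$ is $C_0$-Lipschitz along it.
\end{enumerate}
\end{prop}

\begin{proof}
Realize the hyperbolic pieces by disjoint compact $\pi_1$-injective submanifolds of $W-(\U\cup\partial W)$. Each is a compact core of a component of $M(W)$ with finitely many balls removed. Let $P\subset\wt W$ be a lift of one of them, and regard its stabilizer $\Gamma_P$ as a lattice in $G$. Since $\wt W$ is simply connected, each component of $\wt W-P$ is adjacent to exactly one component of $\partial P$, which is a sphere or a plane. We call the closures of these components the \emph{sides} of $P$.

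Choose a continuous $\Gamma_P$-equivariant map $\kappa:\wt W\to\HH\cup S^2_\infty$ as follows. It collapses the sides along spheres to points of $\HH$, and the sides along planes to the corresponding parabolic points. On $\operatorname{int}P$ it is an orientation-preserving homeomorphism onto the complement of a discrete set, and it sends the lines of a collar of each plane to geodesic rays. Choose also a $\Gamma_P$-equivariant Borel map $\phi_P:\wt W\to S^2_\infty$ which is constant on each side and takes finitely many values on each compact set. This is possible because the stabilizer of a side is trivial or parabolic. We make these choices compatibly with the deck group.

Let $p_\xi(x)$ be the mass of $(\phi_P)_*\nu_x$ at $\xi$, and let $\OO_P$ be the open set where all $p_\xi(x)<\frac12$. If $P\ne P'$, the side of $P$ containing $P'$ and the side of $P'$ containing $P$ cover $\wt W$. One of them has $\nu_x$-measure at least $\frac12$. So \emph{the sets $\OO_P$ are pairwise disjoint}. Let $u_y(\xi)$ be the unit vector at $y\in\HH$ pointing to $\xi$, and put
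\[
X_y(x)=\sum_\xi p_\xi(x)u_y(\xi).
\]
For $x\in\OO_P$ the equation $X_y(x)=0$ has a unique solution $y=F_P(x)$, the conformal barycenter \cite{DE}. It depends smoothly on the weights. By disjointness, the maps $F_P$ descend to one map $F:\OO\to M(W)$. Property (ii) holds because a component of the preimage of $\U$ lies in a single side of each $P$.

Put $H=\sum p_\xi\,u_y(\xi)\otimes u_y(\xi)$ at $y=F_P(x)$. There are at least three atoms, so $\|H\|<1$. Differentiating the equation gives $(I-H)\,dF=\sum dp_\xi\,u_y(\xi)$. By the Cauchy--Schwarz inequality,
\[
|\langle(I-H)\,dF(v),v'\rangle|\le2L|v|\,\langle Hv',v'\rangle^{1/2}.
\]
With Proposition~\ref{prop:bcg} this gives (iii). For (iv), note that as long as $\|H\|\le\frac9{20}$ along the path, the derivatives of $F$, and hence of $H$, are bounded by an absolute constant. Moreover $p_\xi\le\|H\|$, so the path cannot leave $\OO_P$ during this time.

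It remains to prove (i). For each tetrahedron $s$ of $\wt W$ choose, equivariantly, a compact connected set $K_s$ containing $s$ and the supports of all $\nu_x$ with $x\in s$. Let $C_s$ be the convex hull of $\phi_P(K_s)\cup\kappa(K_s)$. If $K_s$ misses $P$, then $C_s$ lies in a geodesic. The other $s$ fall into finitely many $\Gamma_P$-orbits. For them, $C_s$ lies in the convex hull of a finite subset of $\HH\cup S^2_\infty$, so it has finite volume. Hence almost every $y\in\HH$ lies in only finitely many $C_s$. We may also assume that $y$ is on no geodesic joining two values of $\phi_P$, or joining the values of $\phi_P$ and $\kappa$ on a side.

Let $X^0_y(x)\in T_y\HH$ be the position of $\kappa(x)$ in the Klein model centered at $y$. It has exactly one zero, of local degree $1$. A convex combination of $X_y$ and $X_y^0$ can vanish on $s$ only if $y\in C_s$. It does not vanish on $\partial\wt W$, by admissibility and the choice of $y$. So the zeros stay in a compact subset of the interior during the linear homotopy, and $X_y$ has degree $1$ at the origin. A zero of $X_y$ outside $\OO_P$ would force two antipodal atoms of mass $\frac12$, which is excluded. Thus the zeros are the points of $F_P^{-1}(y)$. For almost every $y$ these are regular points of $F_P$, and there $dX_y=(I-H)\,dF_P$. Hence $\Jac F_P>0$ at one of them.
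\end{proof}

\section{Proof of Main Theorems}\label{sec:proof}

We begin with the construction of the approximations.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Fix $D$, and take the finite complexes of Proposition~\ref{prop:flat}. Call a vertex \emph{regular} if its link is a sphere or a disc, all triangles of its closed star are flat, and this star develops to an embedded geodesic complex in $\HH$ with tetrahedra of diameter less than $3$. If the link is a disc, we also require that the vertex lie on a boundary torus all of whose vertices have these properties. Apart from flatness, these are open local conditions which hold in $Z$. So the proportion of regular vertices tends to one.

Let $N$ be the derived neighborhood of the full subcomplex spanned by the regular vertices. It is a compact hyperbolic 3-manifold with a geodesic triangulation. Its volume $V$ is comparable to its number of tetrahedra. Its boundary consists of a union $T$ of tori as above, and a surface $S$ with $o(V)$ triangles and bounded degrees. Let $\U\subset N$ be the union of those components of the marked subcomplex which lie in $N-S$ and are collars of components of $T$.

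Put $R=D/3$. By Lemma~\ref{lem:tri}(iii), every closed ball of radius $R+1$ in $Z$ misses $\partial Z$ or lies in the collar. Such balls, and the components of the collar, are contained in finite subcomplexes. So by local convergence the alternative in (A3) holds, with radius $R$, outside $o(V)$ tetrahedra of $N$. Also, $\area(T)/V$ tends to the area of $\partial Z$ per unit volume of $Z$, and $N$ with a uniform base point converges in law to $Z$.

Apply Lemma~\ref{lem:close}. It replaces $N$ by several copies and adds a vanishing proportion of tetrahedra. Finally let $D\to\infty$ along a diagonal sequence. Then (A1) and (A3) hold by construction, and (A2) and (A4) follow from Lemma~\ref{lem:tri}(iv) and (ii).
\end{proof}

Next we compare the approximation with its geometrization.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Write $M_k=M(W_k)$. Apply Lemma~\ref{lem:vol}, using the developing map at the vertices of $N_k$. Straightened triangles have area at most $\pi$, and straightened tetrahedra have volume at most $v_3$. So (A1)--(A3) give
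\begin{equation}\label{eq:lower}
\vol M_k\ge V_k-o(V_k).
\end{equation}

\emph{The family of measures.} Put $r=R_k/2$. For $p\in\HH$, let $\beta_p$ be the probability measure whose density is proportional to $e^{-2t}(r-t)_+^2$, where $t$ is the distance to $p$. By rotational symmetry, $p\mapsto\beta_p$ is $L_k$-Lipschitz with
\[
L_k^2=\frac13\cdot\frac{\int_0^r(1+r-t)^2e^{-2t}\sinh^2t\,dt}{\int_0^r(r-t)^2e^{-2t}\sinh^2t\,dt}\longrightarrow\frac13 .
\]
Suppose that $x\in\wt W_k$ lies over a point of $N_k$ at distance more than $r$ from $\partial N_k$. Push the measure forward by a local isometry from a hyperbolic ball to $\wt W_k$ sending the center to $x$. This defines a locally $L_k$-Lipschitz family $\beta_x$.

Let $\lambda_v$ be the barycentric coordinates on $\wt W_k$; on geodesic tetrahedra we take those of the hyperboloid model. Put $\alpha_x=\sum\lambda_v(x)^2\delta_v/\sum\lambda_v(x)^2$. Let $\tau$ be linear on each simplex, equal to $0$ at the vertices of $N_k$ at distance at least $r+4$ from $\partial N_k$, and equal to $\pi/2$ at all other vertices. Then
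\[
\nu_x=\cos^2\tau(x)\,\beta_x+\sin^2\tau(x)\,\alpha_x
\]
is admissible. On each tetrahedron, with the metric of the standard Euclidean simplex, it is Lipschitz with an absolute constant. It equals $\beta_x$ at distance at least $r+7$ from $\partial N_k$.

\emph{The volume comparison.} Let $F_k:\OO_k\to M_k$ be given by Proposition~\ref{prop:bar}, and set $\Jac F_k=0$ off $\OO_k$. By (iii) of that proposition, each of the $o(V_k)$ exceptional tetrahedra in (A3) contributes a bounded amount to $\int|\Jac F_k|$. A point of any other tetrahedron either lies outside $\OO_k$, by (ii), or is at distance more than $R_k$ from $\partial N_k$. In the second case $|\Jac F_k|\le(\sqrt3L_k)^3=1+o(1)$. With (i) and \eqref{eq:lower}, we get
\begin{equation}\label{eq:chain}
V_k-o(V_k)\le\vol M_k\le\int(\Jac F_k)_+\le\int|\Jac F_k|\le V_k+o(V_k).
\end{equation}
Hence $\vol M_k/V_k\to1$. By the area formula, $\int_{M_k}(\#F_k^{-1}(y)-1)\,dy=o(V_k)$, and the integrand is nonnegative almost everywhere.

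It follows from \eqref{eq:chain} that there are $\delta_k\to0$ and sets $\mathcal B_k\subset N_k$ of volume $o(V_k)$ such that every $x\in N_k-\mathcal B_k$ satisfies
\begin{equation}\label{eq:good}
d(x,\partial N_k)>R_k,\qquad|\Jac F_k(x)-1|\le\delta_k,\qquad F_k^{-1}(F_k(x))=\{x\}.
\end{equation}
By Propositions~\ref{prop:bcg} and \ref{prop:bar}(iii), we have $H\to I/3$ and $\|dF_k\|\le1+o(1)$ uniformly at these points. Moreover, if $x_k$ is uniform in $N_k-\mathcal B_k$, then the law of $F_k(x_k)$ is within $o(1)$ in total variation of the normalized volume of $M_k$. So it suffices to show that $(M_k,F_k(x_k))$ converges in law to $\mu$.

\emph{Identification of the limit.} Let $e_k$ be a local isometry from the ball $B(o,R_k)\subset\HH$ to $N_k$ with $e_k(o)=x_k$. By Fubini's theorem, the expected volume of $e_k^{-1}(\mathcal B_k)$ in any fixed ball tends to zero. We may pass to a subsequence and use Skorokhod's theorem. Then, almost surely, these volumes tend to zero and $(N_k,x_k)$ converges to a pointed manifold $\Gamma\backslash\HH$ of law $\mu$. Fix such an outcome, and normalize the $e_k$ so that they converge to the covering map. We show that every subsequence of $(M_k,F_k(x_k))$ has a further subsequence converging to $\Gamma\backslash\HH$.

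In any fixed ball, the points outside $e_k^{-1}(\mathcal B_k)$ are eventually $r_0/2$-dense. By Proposition~\ref{prop:bar}(iv), $F_k\circ e_k$ is then defined and $C_0$-Lipschitz on the whole ball. Lift it to a map $f_k$ into $\HH$ fixing $o$, and let $\Lambda_k$ be the deck group of the relevant component of $M_k$. Along a subsequence, $f_k$ converges locally uniformly to a map $f$, and $\Lambda_k$ converges to a closed subgroup $\Lambda$. Almost everywhere $\|df\|\le1$, and $\Jac f=1$ by the weak continuity of Jacobians. So $df$ is an orientation-preserving isometry almost everywhere, and $f\in G$ by Liouville's theorem. We may assume that $f$ is the identity.

Let $\gamma\in\Gamma$. There are $\gamma_k\to\gamma$ with $e_k\gamma_k=e_k$ on larger and larger balls. Then $f_k\gamma_k=\lambda_kf_k$ for some $\lambda_k\in\Lambda_k$, and $\lambda_k\to\gamma$. Thus $\Gamma\subset\Lambda$.

Conversely, suppose that $\lambda_k\in\Lambda_k$ converges to $\lambda\notin\Gamma$. Choose a small closed ball $B$ such that $B$ and $\lambda B$ have disjoint images in $\Gamma\backslash\HH$. For large $k$, the sets $e_k(B)$ and $e_k(\lambda B)$ are disjoint. Let $B'$ be the concentric ball of half the radius. Since $\lambda_k^{-1}f_k\lambda$ and $f_k$ both tend to the identity, a degree argument gives $f_k(B')\subset\lambda_k^{-1}f_k(\lambda B)$. So every point of $e_k(B')$ has the same image under $F_k$ as some other point. By \eqref{eq:good}, $B'\subset e_k^{-1}(\mathcal B_k)$, which is a contradiction. Hence $\Lambda=\Gamma$.
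\end{proof}

We can now deduce the main theorem and its corollaries.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (iv) implies (ii) and (iii), and each of these implies (i) by Lemma~\ref{lem:easy}. Assume (i). By Theorems~\ref{thm:exist} and \ref{thm:hyp}, $\mu$ is a BS-limit of complete hyperbolic 3-manifolds of finite volume. By Thurston's Dehn filling theorem \cite{Th}, each cusped component is a geometric limit of closed hyperbolic manifolds whose volumes converge to its volume. It is therefore also their BS-limit, and (iv) follows.

If $\mu$ is ergodic, it is an extreme point of the closed convex hull of the IRSs of connected closed hyperbolic 3-manifolds. By Milman's theorem it lies in the closure of this set, as in \cite{G26}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fg}]
The second statement follows from Proposition~\ref{prop:graphs}(i). For the first, Ab\'ert and Biringer \cite[Theorem 1.12]{AB} proved that a unimodular random hyperbolic 3-manifold with finitely generated fundamental group is almost surely $\HH$, or of finite volume, or a doubly degenerate structure on $\Sigma\times\R$ with $\Sigma$ of finite type. By convexity we may treat the three cases separately. The first is co-sofic by residual finiteness of a lattice, and the second is co-sofic by definition. In the third case the thick part is connected and has two ends. A Borel net in it, with nearby points joined by edges, is a cross section with a two-ended graph. Its relation is hyperfinite, hence sofic, by Proposition~\ref{prop:graphs}.
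\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:normal}]
Suppose that $Q=\Gamma/K$ is sofic. Induce the action of $\Gamma$ on the Bernoulli shift $[0,1]^Q$ to $G$. The stabilizers of the induced action are random conjugates of $K$. It has a cross section whose relation is the orbit relation of the shift, which is sofic by Proposition~\ref{prop:graphs}(i). So Theorem~\ref{thm:main} applies.

For the converse, Gelander \cite{G26} proved that if $K$ is normal in a cocompact lattice $\Gamma$, has discrete centralizer in $G$, and induces a co-sofic IRS, then $\Gamma/K$ is sofic. The centralizer is trivial if $K\ne1$. If $K=1$, then $\Gamma$ is residually finite, hence sofic.
\end{proof}

\end{document}
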